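\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\grX}{\mathfrak X}
\newcommand{\grS}{\mathfrak S}
\newcommand{\grt}{\mathfrak t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\bfa}{\boldsymbol a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Vu's theorem with linearly many summands]{On Vu's theorem in Waring's problem with linearly many summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
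Let $k\geq 2$ and $s\geq 4k$, and let $\psi$ be a slowly varying function tending to infinity. We show that there is a set $\grX$ of $k$-th powers for which the number $R_s(n;\grX)$ of representations of $n$ as a sum of $s$ elements of $\grX$ satisfies
$$R_s(n;\grX)\sim\grS(n)\psi(n)$$
for almost all $n$, where $\grS(n)$ is the singular series of Waring's problem. When $k\geq 8$ is a power of two, fewer summands cannot represent almost all integers.

If $s\geq 7k$, or if $k$ is large and $s\geq 5.1k$, the formula holds for all large $n$ provided that $\psi(n)/\log n\to\infty$, and there is a set with $R_s(n;\grX)\asymp\log n$. These conclusions were previously known with about $k\log k$ summands.
\end{abstract}
\maketitle

\section{Introduction}
Let $G(k)$ be the least $s$ for which the $k$-th powers of nonnegative integers form an asymptotic basis of order $s$. Br\"udern and Wooley \cite{BW} proved that $G(k)\leq\lceil k(\log k+4.20032)\rceil$. Recently Chow and Dietmann \cite{CD} showed that $G(k)\ll k$, and Davidson \cite{Da1,Da2} obtained $G(k)<6.873k$ for all $k$, with the coefficient $6.216\ldots$ for large $k$.

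Nathanson \cite{Nat} asked how thin a subbasis of the $k$-th powers can be. For a set $\grX$ of positive $k$-th powers, let $R_s(n;\grX)$ count the solutions of
$$n=x_1^k+\ldots+x_s^k,\qquad x_i^k\in\grX.$$
Vu \cite{Vu} found sets with $R_s(n;\grX)\asymp\log n$ when $s$ is exponentially large in $k$. Wooley \cite{WVu} reduced the number of summands to $(1+o(1))k\log k$, and Pliego \cite{Pli} to $k(\log k+4.20032)$. Write
$$S(q,a)=\sum_{x=1}^qe(ax^k/q),\qquad \grS(n)=\sum_{q=1}^\infty\sum_{\substack{a=1\\(a,q)=1}}^q\big(q^{-1}S(q,a)\big)^se(-an/q).$$
In the same range, Pliego obtained $R_s(n;\grX)\sim\grS(n)\psi(n)$ for slowly growing $\psi$ with $\psi(n)/\log n\to\infty$. For $\psi(n)=O(\log n)$ he obtained this formula for almost all $n$, provided that $k\geq14$ and $s\geq k(\log k+3.20032)$. T\'afula \cite{Taf} treated regularly varying $\psi$ with $\psi(n)/\log n\to\infty$, using $k^2-k+O(\sqrt k)$ summands. Our purpose is to prove such results with $O(k)$ summands.

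We call $\psi$ \emph{regular of index $\kappa$} if it tends to infinity and $\psi(x)=x^\kappa\ell(x)$, where $\ell$ is positive, measurable, slowly varying, and bounded away from $0$ and $\infty$ on bounded subsets of $[1,\infty)$. Given $\upsilon>0$, put
\begin{equation}\label{Xi}
\Xi(n)=n^{-\upsilon}+\sup_{1\leq x\leq n}\Big(\frac xn\Big)^{\upsilon}\Big|\frac{\ell(x)}{\ell(n)}-1\Big|.
\end{equation}
Then $\Xi(n)\to0$ by \cite[Theorems 1.2.1 and 1.5.6]{BGT}.

\begin{thm}\label{t1}
Let $k\geq2$ and $s\geq4k$. There is $\upsilon>0$ such that, for every regular $\psi$ of index $0$, some set $\grX$ of $k$-th powers has the following properties. For large $X$,
\begin{equation}\label{size}
|\grX\cap[1,X]|\asymp(X\psi(X))^{1/s}.
\end{equation}
Uniformly for $0<\delta\leq1$, the formula
$$R_s(n;\grX)=\grS(n)\psi(n)\big(1+O(\delta+\Xi(n))\big)$$
holds for all but $O(Ne^{-\upsilon\delta^2\psi(N)}+N^{1-\upsilon})$ integers $n\in[N,2N]$. If $\psi(x)=o(\log x)$, then all but $O(N^{1-\upsilon})$ integers $n\in[N,2N]$ satisfy
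\begin{equation}\label{upper}
R_s(n;\grX)\ll\frac{\grS(n)\log n}{\log(\log n/\psi(n))}.
\end{equation}
\end{thm}

Here $\grS(n)\asymp1$ by \cite[Theorems 4.3 and 4.6]{Vau}. The functions in \cite{Pli} are increasing and satisfy $\psi(n/\varphi(n))\sim\psi(n)$ for some $\varphi\to\infty$. They are regular of index $0$, and for them
$$\Xi(n)\leq n^{-\upsilon}+\varphi(n)^{-\upsilon}+1-\psi(n/\varphi(n))/\psi(n).$$
Thus we also replace the term $(\log n)^{-\upsilon}$ of \cite[Theorem 1.3]{Pli} by $n^{-\upsilon}$.

The order of magnitude of $s$ is optimal, since \eqref{size} forces $s>k$. When $k\geq8$ is a power of two, the number $4k$ is itself optimal. Indeed, if a sum of fewer than $4k$ such powers is divisible by $4k$, then all its terms are even, so the class $4k$ modulo $8k$ is missed.

\begin{thm}\label{t2}
Let $k\geq2$, $s\geq7k$ and $0\leq\kappa<s/k-1$. There are $\upsilon,C>0$ such that, for every regular $\psi$ of index $\kappa$, some set $\grX$ of $k$-th powers satisfies \eqref{size} and the following.
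\begin{enumerate}
\item[(a)] If $\psi(x)\geq C\log x$ for large $x$, then for all large $n$
$$|R_s(n;\grX)-\grS(n)\psi(n)|\leq C\grS(n)\psi(n)\Big(\Xi(n)+\Big(\frac{\log n}{\psi(n)}\Big)^{1/2}\Big).$$
\item[(b)] If $\psi(x)=o(\log x)$, then \eqref{upper} holds for all large $n$.
\item[(c)] Suppose that $\kappa=0$, that $\omega(X)\leq X$, and that $\omega(X)$ and $\omega(X)\psi(X)/\log X$ tend to infinity. Then $R_s(n;\grX)\sim\grS(n)\psi(n)$ for all but $o(\omega(X))$ integers $n\in[X,X+\omega(X)]$.
\end{enumerate}
\end{thm}

Taking $\psi$ to be a large multiple of $\log 2x$ gives Vu's theorem in this range.

\begin{cor}\label{c1}
If $k\geq2$ and $s\geq7k$, some set $\grX$ of $k$-th powers satisfies $R_s(n;\grX)\asymp\log n$ and $|\grX\cap[1,n]|\asymp(n\log n)^{1/s}$ for all large $n$.
\end{cor}

\begin{thm}\label{t3}
Let $k$ be sufficiently large. Then Theorem \ref{t2} and Corollary \ref{c1} hold for $s\geq5.1k$. If $k$ is not a power of two, Theorem \ref{t1} holds for $s\geq2.55k$. Theorem \ref{t1} also holds for $k=3$ and $s\geq4$.
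\end{thm}

The statement for cubes is best possible. The coefficient $5.1$ is smaller than those quoted above for $G(k)$ itself, and it requires a new mean value estimate.

All these results come from one principle. For a finite set $\cA\subset\NN$ put
$$f(\alpha;\cA)=|\cA|^{-1}\sum_{x\in\cA}e(\alpha x^k).$$
Call $t\geq2$ \emph{attainable} if for each $\eps>0$ there is $c>0$ such that, for all large $P$, some set $\cA\subset[1,P]$ of integers with no prime factor $p\leq P^c$ satisfies
$$|\cA|\geq P^{1-\eps},\qquad\int_0^1|f(\alpha;\cA)|^td\alpha\leq P^{\eps-k}.$$
Let $\grt(k)$ be the infimum of the attainable numbers. Parseval's identity and H\"older's inequality give $\grt(k)\geq2k$.

\begin{thm}\label{t4}
Let $k\geq2$ and $s\geq4$, and confine $n$ to a set on which $\grS(n)\gg1$. Then the conclusions of Theorem \ref{t1} hold whenever $s>\grt(k)/2$, and those of Theorem \ref{t2} hold whenever $s>\grt(k)$.
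\end{thm}

\begin{thm}\label{t5}
One has $\grt(k)<7k$ for all $k\geq2$. Moreover $\grt(3)<8$, and $\grt(k)<5.1k$ for all sufficiently large $k$.
\end{thm}

For $k\geq21$ the first assertion is deduced from Davidson's preprint \cite{Da1}, whose constant has a computer certificate. Our results for $k\leq20$ and for large $k$ do not depend on it. One expects that $\grt(k)=2k$. We have not proved that $\grt(k)<4k$ in general, which would give Theorem \ref{t2} for all $s\geq4k$. Nor do we decide whether the exceptional set in Theorem \ref{t1} is necessary when $\psi(n)=O(\log n)$.

To prove Theorem \ref{t5} we follow Chow and Dietmann \cite{CD} in removing a factor $m$ from the variable and counting large values on the fibres of $\alpha\mapsto m^k\alpha$. Their Gram matrix argument treats values of relative size $X^{-\sigma}$ when certain rational exponential sums save $X^{2\sigma}$. Our new device is to keep one large fibre in reserve. Each later large fibre forces the reserved one to grow, so there are only boundedly many of them, and a saving of $X^\sigma$ suffices.

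Theorem \ref{t4} assumes no Weyl estimate and no major arc approximation for $\cA$. We create both by multiplying $\cA$ by a short free variable. For almost all $n$, we control overlapping representations on average over $n$, rather than for every choice of the common summands as in \cite{Pli}. This halves the number of variables.

Sections \ref{s2}--\ref{s4} contain the proof of Theorem \ref{t5}. In Section \ref{s5} we construct a weight on the integers, and in Section \ref{s6} we apply the circle method to it. The random sets are introduced in Section \ref{s7}, and the proofs are completed in Section \ref{s8}. Integrals without limits, and the norms $\|\cdot\|_u$, are taken over $\mathbb R/\ZZ$. Statements involving $\eps$ hold for every $\eps>0$.

\section{Mean value estimates for products of primes}\label{s2}
We begin with a form of Bourgain's large values argument \cite{Bo1}. Put $\varpi=\max(2^{1-k},1/(k(k-1)))$.

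\begin{lem}\label{large}
Let $\Phi(\alpha)=P^{-1}\sum_{x\leq P}c_xe(\alpha x^k)$ with $|c_x|\leq1$. If $v>0$ and $u\geq\max(v,2k)$, then
$$\int|\Phi|^u\ll P^\eps\Big(P^{-k}+P^{-(u-v)\varpi/2}\int|\Phi|^v\Big).$$
\end{lem}
\begin{proof}
It suffices to show, for $\lambda\geq P^{\eps-\varpi/2}$, that the set $B$ on which $|\Phi|\geq\lambda$ has measure $\mu\ll P^{\eps-k}\lambda^{-2k}$. Let $\Phi_0$ be the sum with all $c_x=1$. Integrating $|\Phi|$ over $B$ and applying Cauchy's inequality in $x$ gives $\lambda^2\mu^2\leq\iint_{B\times B}|\Phi_0(\alpha-\beta)|$. Hence
$$\lambda^{2k}\mu^2\leq\iint_{B\times B}|\Phi_0(\alpha-\beta)|^kd\alpha\,d\beta.$$
By Weyl's inequality, \cite[Theorem 5]{Bo2} and \cite[Theorems 4.1, 4.2 and Lemma 2.8]{Vau},
$$|\Phi_0(\alpha)|^k\ll P^{\eps-k\varpi}+\Upsilon(\alpha),\qquad\Upsilon(\alpha)=\sum_{q\leq P}\sum_{a=1}^q\frac1{q(1+P^k\|\alpha-a/q\|)}.$$
The $h$-th Fourier coefficient of $\Upsilon$ is $\ll\min(P^{-k}\log P,1/|h|)\,\#\{q\leq P:q\mid h\}$. This is $O(P^{\eps-k})$ for $h\neq0$, and $O(P^{1+\eps-k})$ for $h=0$. Since $k\varpi\leq k-1$, Parseval's identity gives $\lambda^{2k}\mu^2\ll P^{\eps-k\varpi}\mu^2+P^{\eps-k}\mu$, as required.
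\end{proof}

Fix $n$ and let $U\to\infty$. Until the end of Section \ref{s4}, the notation $A\lesssim B$ means $|A|\leq U^{o(1)}B$, and implied constants may depend on $k$ and $n$ unless we say otherwise. Let $\mathcal P_1,\ldots,\mathcal P_n$ be disjoint sets of primes in $(U,2U]$, each with at least $U/(\log U)^2$ elements. For $I\subset\{1,\ldots,n\}$ let $\cA_I$ be the set of products $\prod_{i\in I}p_i$ with $p_i\in\mathcal P_i$, and put $f_I(\alpha)=f(\alpha;\cA_I)$. When $J\subset I$,
\begin{equation}\label{factor}
f_I(\alpha)=|\cA_J|^{-1}\sum_{m\in\cA_J}f_{I\setminus J}(m^k\alpha).
\end{equation}
For $v\geq0$, let $e_v(n)$ be the least number such that
$$\int|f_{\{1,\ldots,n\}}|^v\lesssim U^{e_v(n)-kn}$$
uniformly in the sets $\mathcal P_i$. Put $E(v)=\limsup_{n\to\infty}e_v(n)/n$. Then $E$ is nonnegative and nonincreasing, and $E(0)=k$. Taking $n$ large and $2U=P^{1/n}$ in Lemma \ref{large}, we obtain
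\begin{equation}\label{tE}
\grt(k)\leq\max(2k,\,v+2E(v)/\varpi).
\end{equation}

\begin{prop}\label{known}
One has $\grt(3)<8$, and $\grt(k)<7k$ for every $k\geq2$.
\end{prop}
\begin{proof}
Recall that $\Delta_v$ is an admissible exponent if the Weyl sum over the $P^\eta$-smooth numbers up to $P$ has $v$-th moment $O(P^{v-k+\Delta_v+\eps})$ for $\eta$ small in terms of $\eps$. For even $v$, orthogonality gives $E(v)\leq\Delta_v$. When $k=2$ one may take $\Delta_4=0$. When $k=3$ one may take $\Delta_6<1/4$, by \cite[Theorem 1.2]{Wcu}. Both cases now follow from \eqref{tE}.

Let $4\leq k\leq20$. Put $\tau=\max_v(k-2\Delta_v)/v^2$ and $G_0=\min_v(v+\Delta_v/\tau)$, over even $v$. By \cite[Theorem 5.3]{BW}, with a trivial estimate on major arcs of height $P^\eps$, the exponent $\Delta_v=0$ is admissible for $v>G_0$. So it suffices to check that $G_0<7k-2$. For $15\leq k\leq20$ one has $G_0<8k-23$ by \cite[Section 8]{BW}. For $4\leq k\leq14$ we use \cite[Theorem 2.1]{W93}, which states that the solution of $\Delta_ve^{\Delta_v/k}=ke^{1-v/k}$ is admissible for even $v\geq4$. The choice $v=2k$ gives $\tau\geq1/(9.03k)$, and $v=6k$ then gives $G_0\leq6k+0.061k^2<7k-2$.

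Let $k\geq21$. Davidson \cite[Sections 2, 5 and 6]{Da1} provides an even $v<6.873k$ and, for all large $P$, a set $\mathcal D\subset[1,P]$ with $|\mathcal D|\gg P$ and $\int|f(\alpha;\mathcal D)|^v\ll P^{-k}$. The logarithm of the $P^c$-smooth part of $x$ has mean $O(c\log P)$ over $x\leq P$. If $c$ is small, then at least half of $\mathcal D$ has smooth part at most $P^\eps$. Hence $\gg P^{1-\eps}$ of its elements have the same smooth part. Dividing these by that part gives a set $\cA$ free of primes $p\leq P^c$. By orthogonality $\int|f(\alpha;\cA)|^v\ll P^{v\eps-k}$, so $v$ is attainable.
\end{proof}

\section{Exponential sums on fibres}\label{s3}
In this section $M$ is a product of boundedly many distinct primes in $(U,2U]$, and $X\leq U^{O(1)}$. We call $(r,b)$ a \emph{suitable pair} if, for some integer $D$ with $1\leq D\leq k-2$,
$$b=\frac{D+1-r}{D(D+1)},$$
where $0<r\leq2$ if $D=1$, and $D\leq r\leq D+1$ if $D\geq2$. The next lemma is an arithmetic analogue of Heath-Brown's derivative test \cite{HB}, and we follow his method. Related estimates are in \cite{CD,Da1,Da2}.

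\begin{lem}\label{sum}
Let $(r,b)$ be suitable, and let $\phi\in\ZZ[x]$ be congruent, coefficient by coefficient, to $x^k$ or to $kx^{k-1}$ modulo $M$. Suppose that $d\mid M^k$, $M^2<d\leq X^r$ and $(a,d)=1$. Then for every interval $\cI\subset[1,X]$,
$$\Sigma:=\sum_{x\in\cI,\ (x,M)=1}e(a\phi(x)/d)\lesssim MX^{1-b}.$$
\end{lem}
\begin{proof}
Write $d=X^\rho$. We prove that $\Sigma\lesssim MX^{\rho/2}$, and that
\begin{equation}\label{HB}
\Sigma\lesssim MX^{1-\min(1,D+1-\rho)/(D(D+1))}
\end{equation}
whenever $2\leq D\leq k-2$ and $(D+1)/2\leq\rho\leq D+1$. To see that this suffices, let $D_0$ be the integer belonging to the pair. Use the first bound if $D_0=1$ or $\rho\leq3/2$, and otherwise use \eqref{HB} with $D=\min(D_0,\lceil\rho\rceil)$.

For $D\geq1$ put
$$d_1=\prod_{p\mid M}p^{\max(1,\lceil v_p(d)/(D+1)\rceil)},\qquad d_2=d/(d,d_1^D).$$
Then $d\mid d_1^{D+1}$, $d_2\mid d_1$, and
\begin{equation}\label{d12}
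d_1\leq Md^{1/(D+1)},\qquad d_2\geq M^{-D}d^{1/(D+1)}.
\end{equation}
Modulo $1$, we have $a\phi(x+d_1h)/d\equiv\sum_{j=0}^Dc_j(x)h^j$, where $c_j(x)=ad_1^j\phi^{(j)}(x)/(j!\,d)$. Let $x$ be coprime to $M$. Then so are $\phi^{(D)}(x)$ and $\phi^{(D+1)}(x)$. Thus $c_D(x)$ has denominator exactly $d_2$. By Hensel's lemma, each of its values modulo $1$ arises from $O(1)$ classes $x$ modulo $d_2$. When $D=1$ we have $d_2>1$, and summing over $h$ gives the first bound:
$$\Sigma\ll\sum_{x\leq d_1,\ (x,M)=1}\|c_1(x)\|^{-1}\lesssim d_1\leq Md^{1/2}.$$

Now let $D\geq2$, $w=D(D+1)$ and $H=X/d_1$. We may assume that $H\geq1$, since otherwise \eqref{HB} is trivial. Let $T(\mathbf c)$ be the maximum of $|\sum_he(c_1h+\ldots+c_Dh^D)|$ over subintervals of $[-H,H]$. Every $x\leq X$ may serve as base point for its class modulo $d_1$, so
$$\Sigma\ll H^{-1}\sum_{x\leq X,\ (x,M)=1}T(\mathbf c(x)).$$
Divide $(\mathbb R/\ZZ)^D$ into boxes with sides $1/\lceil H^j\rceil$, $1\leq j\leq D$. By partial summation, $T$ varies by at most a constant factor on each box. Completion and Vinogradov's mean value theorem \cite{BDG,W3} give $\int T^w\,d\mathbf c\lesssim H^{w/2}$. The sum over the boxes of $\sup T^w$ is therefore $\lesssim H^w$. H\"older's inequality yields
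\begin{equation}\label{spacing}
\Sigma\lesssim X(\mathcal N/X^2)^{1/w},
\end{equation}
where $\mathcal N$ counts the $x,x'\leq X$ coprime to $M$ with $\|c_j(x)-c_j(x')\|\leq H^{-j}$ for $j=D-1$ and $j=D$.

Write $x'=x_0+d_1h$ with $1\leq x_0\leq d_1$ and $0\leq h\leq H$. Modulo $1$,
$$c_D(x')\equiv c_D(x_0),\qquad c_{D-1}(x')\equiv c_{D-1}(x_0)+Dhc_D(x_0).$$
Given $x$, there are $O(d_1(H^{-D}+d_2^{-1}))$ choices for $x_0$. The difference $h'$ of two corresponding values of $h$ satisfies $|h'|\leq H$ and $\|Dh'c_D(x)\|\leq(D+2)/H$. The number of such pairs $(x,h')$ is
$$\ll X+\frac X{d_2}\sum_{1\leq h'\leq H}\Big(\frac{d_2}H+(Dh',d_2)\Big)\lesssim X\Big(1+\frac H{d_2}\Big).$$
By \eqref{d12} and the inequality $\rho\geq(D+1)/2$, it follows that
$$\mathcal N/X^2\lesssim(H^{-D}+d_2^{-1})(H^{-1}+d_2^{-1})\ll M^{2D}(X^{\rho-D-1}+X^{-1}).$$
Together with \eqref{spacing}, this proves \eqref{HB}.
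\end{proof}

Write $\Gamma_q=q^{-k}\ZZ/\ZZ$. We now estimate mean squares over product sets.

\begin{lem}\label{product}
Let $(r,b)$ be suitable. Let $M=q_1qm$, with $M^2\leq X$ and $q^k,m^k\leq X^r$. Let $\Phi(\gamma)=X^{-1}\sum c_xe(\gamma x^k)$, summed over $x\leq X$ coprime to $M$, with $|c_x|\leq1$. For $L\subset\Gamma_q$ and $R\subset\Gamma_m$ put
$$\Theta=\sum_{\gamma\in\Gamma_{q_1}+L+R}|\Phi(\gamma)|^2.$$
\begin{enumerate}
\item[(i)] If $h\leq b$ and $q_1^k\leq X^{1-h}$, then
$$\Theta\lesssim M^4(|L|+|L|^2X^{-h})^{1/2}(|R|+|R|^2X^{-h})^{1/2}.$$
\item[(ii)] If $q_1=1$, then
$$\Theta\lesssim(|L|+|L|^2M^2X^{-2b})^{1/2}(|R|+|R|^2M^2X^{-2b})^{1/2}.$$
\end{enumerate}
\end{lem}
\begin{proof}
Put $K_L(z)=\sum_{\gamma\in L}e(\gamma z)$, and define $K_R$ likewise. With $x,y\leq X$ coprime to $M$ throughout,
$$\Theta=q_1^kX^{-2}\sum_{q_1^k\mid x^k-y^k}c_x\overline{c_y}K_L(x^k-y^k)K_R(x^k-y^k).$$
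Let $\mathcal Q$ be a set of pairs containing all those that contribute. By Cauchy's inequality,
\begin{equation}\label{CS}
\Theta^2\leq\sum_{\gamma,\gamma'\in L}T(\gamma-\gamma')\sum_{\gamma,\gamma'\in R}T(\gamma-\gamma'),
\end{equation}
where now $T(\gamma)=q_1^kX^{-2}\sum_{(x,y)\in\mathcal Q}e(\gamma(x^k-y^k))$. The denominator $d$ of any frequency in \eqref{CS} divides $q^k$ or $m^k$, so it takes $O(1)$ values.

For (ii), let $\mathcal Q$ contain all pairs. Then $T\geq0$. If $d\leq X$, orthogonality gives $\sum_{a=1}^dT(a/d)\ll1$, because a unit has $O(1)$ $k$-th roots modulo $d$. If $d>X$, Lemma \ref{sum} gives $T(\gamma)\lesssim M^2X^{-2b}$. This proves (ii).

For (i), at the cost of a factor $M^2$ we may suppose that $c_x$ is supported on one class modulo $M$. Then $q_1^k\mid x^k-y^k$ implies $q_1^k\mid x-y$. So we let $\mathcal Q$ consist of the pairs $(y+j,y)$ with $q_1^kqm\mid j$. The terms with $j=0$ contribute at most $X^{-h}$ to $T(\gamma)$. For $j\neq0$, the polynomial $((y+j)^k-y^k)/j$ is congruent to $ky^{k-1}$ modulo $M$. By Lemma \ref{sum}, the $j$ with $d/(d,j)>M^2$ contribute $\lesssim MX^{-b}$. There are $O(M^2X/(q_1^kd))$ other nonzero $j$. Thus $T(\gamma)\lesssim MX^{-h}+M^2/d$. At most $d$ frequencies have denominator $d$, so (i) follows from \eqref{CS}.
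\end{proof}

\section{Iteration with a reserved fibre}\label{s4}
Let $J\subset I$ be nonempty and $m\in\cA_J$. Denote by $f_I^{(m)}$ the part of $f_I$ in which $x$ is coprime to $m$. For $J'\subset J$ let $m_{J'}$ be the divisor of $m$ in $\cA_{J'}$. As in \cite{CD}, inclusion--exclusion gives
$$f_I^{(m)}(\alpha)=\frac1{|\cA_J|}\sum_{\substack{m'\in\cA_J\\(m',m)=1}}f_{I\setminus J}(m'^k\alpha)=\sum_{J'\subset J}\frac{(-1)^{|J'|}}{|\cA_{J'}|}f_{I\setminus J'}(m_{J'}^k\alpha).$$
Call $\alpha$ \emph{singular} if there are a nonempty $J'\subset J$ and $d\in\cA_{J'}$ with
\begin{equation}\label{sing}
|f_{I\setminus J'}(d^k\alpha)|\geq2^{-n-1}|\cA_{J'}|\,|f_I(\alpha)|.
\end{equation}
If $\alpha$ is not singular, then $|f_I^{(m)}(\alpha)|\geq|f_I(\alpha)|/2$ for every $m\in\cA_J$. In that case \eqref{factor} and the first formula for $f_I^{(m)}$ provide coprime $m,m'\in\cA_J$ with
\begin{equation}\label{two}
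\min\big(|f_{I\setminus J}(m^k\alpha)|,|f_{I\setminus J}(m'^k\alpha)|\big)\geq|f_I(\alpha)|/2.
\end{equation}

A \emph{$q$-fibre} of a measurable set $A\subset\mathbb R/\ZZ$ is a nonempty intersection of $A$ with a coset of $\Gamma_q$. We call $A$ \emph{$(q,F)$-thick} if each $q$-fibre has at least $F$ points. We need three facts.
\begin{enumerate}
\item[(F1)] One has $\mes A\leq\mes(m^kA)$. If every $m$-fibre has at most $W$ points, then $\mes A\leq Wm^{-k}\mes(m^kA)$.
\item[(F2)] If $A$ is $(q,F)$-thick and $(m,q)=1$, then $m^kA$ is $(q,F)$-thick.
\item[(F3)] Let $A$ be $(q_1,F_1)$-thick and $(q_1q,F)$-thick, and let $A'\subset A$ have measure $\lambda\mes A$. Then $A'$ has a subset of at least half its measure which is $(q_1,\lambda F_1/4)$-thick and $(q_1q,\lambda F/4)$-thick.
\end{enumerate}
The first two are immediate. For (F3), discard the $q_1$-fibres of $A$ in which $A'$ has relative density below $\lambda/4$. Then do the same with the $q_1q$-fibres and the set that remains. Each operation loses measure at most $(\lambda/4)\mes A$, and the second removes whole $q_1$-fibres.

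\begin{prop}\label{reserve}
Fix $0<g<g'$, a pair $(r,b)$ which is suitable for large $k$, and $0<h\leq gr$. Suppose either that $h\leq b$ and $r_1=1-h$, or that $h\leq2b$ and $r_1=0$. Fix $0<\sigma<(h+gr_1)/2$. If $k$ is sufficiently large, $v\geq v'\geq0$ and $v\geq(1-g)k$, then
$$E(v)\leq\max\big(g'k,\ E(v')-(v-v')\sigma\big).$$
\end{prop}
\begin{proof}
Choose $\theta,\eta\in(0,1/10)$, independently of $k$, such that
\begin{equation}\label{margin}
(1-2\theta)h+gr_1-4\theta\geq2\sigma+2\eta,\qquad g'':=g/(1-3\theta)<g'.
\end{equation}
Take $k$ large, and then $n$ large. Put
$$X=U^n,\qquad W=X^{gr},\qquad W_1=X^{gr_1},$$
$$l=\lfloor(1-2\theta)rn/k\rfloor,\qquad l_1=\lfloor(1-2\theta)r_1n/k\rfloor.$$
Thus $W\leq U^{g''kl}$ and $W_1\leq U^{g''kl_1}$.

A \emph{state} is a triple $(I,A,V)$ with $\mes A>0$, $V\lesssim X^\sigma$, and $|f_I|\geq1/V$ on $A$. Its \emph{mass} is
$$\Psi=U^{k|I|}V^{-v}\mes A\lesssim U^{e_v(|I|)}.$$
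Starting from a state with $|I|=n$, we remove indices step by step, and stop once at least $\theta n$ have gone. Since $k$ is large, at most $2\theta n$ are removed.

We carry along coprime integers $q_1,q$, composed of primes with removed indices, and numbers $F_1,F$ such that $A$ is $(q_1,F_1)$-thick and $(q_1q,F)$-thick. All four are initially $1$. There are three phases: $q_1$ is chosen at the end of the first, and $q$ at the end of the second. If $r_1=0$ the first phase is omitted. At each step we take $J\subset I$, with $|J|=l_1$ in the first phase and $|J|=l$ afterwards.

\emph{Singular steps.} Suppose that at least half of $A$ is singular. Then \eqref{sing} holds with fixed $J'$ and $d$ on a set $A'\subset A$ of measure $\gtrsim U^{-|J'|}\mes A$. Prune $A'$ by (F3), and pass to the state $(I\setminus J',d^kA',2^{n+1}V/|\cA_{J'}|)$. By (F1), its mass $\Psi'$ satisfies
\begin{equation}\label{cost1}
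\Psi\lesssim U^{(k+1-v)|J'|}\Psi'\leq U^{(gk+1)|J'|}\Psi'.
\end{equation}

Otherwise \eqref{two} holds with fixed coprime $m,m'$ on a set $A'\subset A$ of measure $\gtrsim U^{-2|J|}\mes A$, which we again prune by (F3). Put $M=q_1qm$. After translation, each $M$-fibre of $A'$ is a subset $\mathcal G$ of $\Gamma_{q_1}\times\Gamma_q\times\Gamma_m$. Let $L$ and $R$ be its projections to $\Gamma_q$ and $\Gamma_m$. Call the fibre \emph{narrow} if $|R|\leq W$, and \emph{wide} otherwise; in the first phase use $W_1$ in place of $W$. One of these two types carries at least half the measure of $A'$. We discard the other, which does not affect thickness.

\emph{Narrow steps.} We pass to $(I\setminus J,m^kA',2V)$. By (F1),
\begin{equation}\label{cost2}
\Psi\lesssim U^{(g''k+2)|J|}\Psi'.
\end{equation}

\emph{Wide steps.} In the first phase, $A'$ is $(m,W_1)$-thick. We put $q_1=m$ and $F_1=F=W_1$, pass to $(I\setminus J,m'^kA',2V)$, and begin the second phase. In the second phase, $A'$ is $(q_1m,F_1W)$-thick. We put $q=m$ and $F=F_1W$, pass to $(I\setminus J,m'^kA',2V)$, and begin the third phase. In the third phase we pass to $(I\setminus J,m^kA',2V)$. In each case $\Psi\lesssim X^{r+1}U^{2|J|}\Psi'$.

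By (F2), all these projections preserve thickness. The pruning in a step which removes $j$ indices multiplies $F_1$ and $F$ by a factor $\gtrsim U^{-2j}$. The combined effect of all prunings is therefore a factor $\gtrsim X^{-4\theta}$. Throughout the third phase, then,
\begin{equation}\label{thick}
F_1\gtrsim W_1X^{-4\theta},\qquad F\gtrsim W_1WX^{-4\theta}.
\end{equation}

We claim that after a wide step in the third phase, $F$ may be replaced by a number $\gtrsim FX^\eta$. Consider an $M$-fibre $\alpha+\mathcal G$. We have $|\mathcal G|\geq F|R|$, and $|f_{I\setminus J}(m'^k(\alpha+\gamma))|\gtrsim X^{-\sigma}$ for $\gamma\in\mathcal G$. The elements of $\cA_{I\setminus J}$ are coprime to $M$, and multiplication by $m'^k$ permutes each of $\Gamma_{q_1}$, $\Gamma_q$, $\Gamma_m$. By the choice of $l$ and $l_1$, Lemma \ref{product} applies with length $(2U)^{|I\setminus J|}\geq(2U)^{(1-2\theta)n}$. Also $M^4\leq X^\eta$, since $k$ is large. Put $Y=X^{(1-2\theta)h}$. As $|R|>W\geq Y$, we obtain
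$$F|R|X^{-2\sigma}\lesssim X^\eta(|L|+|L|^2/Y)^{1/2}|R|Y^{-1/2}\leq X^\eta|R|(1+|L|/Y).$$
By \eqref{margin} and \eqref{thick}, $FX^{-2\sigma-\eta}\gtrsim X^\eta$. Hence $|L|\gtrsim FYX^{-2\sigma-\eta}$. The projection of $\mathcal G$ to $\Gamma_{q_1}\times\Gamma_q$ has at least $F_1|L|$ points, and $F_1|L|\gtrsim FX^\eta$ by the same two relations. This projection is in bijection with a $q_1q$-fibre of $m^kA'$, and every such fibre arises in this way. The claim follows.

Since $F\leq(q_1q)^k\lesssim X^{r+1}$, there are at most $2+(r+2)/\eta$ wide steps in all. Let $n'$ be the final size of $I$. By \eqref{cost1} and \eqref{cost2}, the initial mass is
$$\lesssim X^CU^{g''k(n-n')+e_v(n')},$$
where $C$ is independent of $k$, $n$ and $v$. Apply this to the $O(\log U)$ dyadic level sets on which $|f_{\{1,\ldots,n\}}|\geq X^{-\sigma}$, and use the $v'$-th moment elsewhere. We find that
$$e_v(n)\leq\max\Big(e_{v'}(n)-(v-v')\sigma n,\ \max_{\theta n\leq j\leq2\theta n}\big(e_v(n-j)+g''kj\big)+Cn\Big).$$
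Letting $n\to\infty$, we see that either $E(v)\leq E(v')-(v-v')\sigma$, or $E(v)\leq g''k+C/\theta\leq g'k$.
\end{proof}

Once $E(v)$ is small we need a step with no loss from pigeonholing. The following is a variant of \cite[Proposition 4.2]{Da1}.

\begin{lem}\label{tail}
Let $k$ be large, $v\geq k$, and let $r$ be an integer with $2\leq r\leq(\log k)^2$. Then
$$E(v+4)\leq\max\Big(\Big(1-\frac rk\Big)E(v),\ E(v)-\frac1{r(r+1)}\Big).$$
\end{lem}
\begin{proof}
Put $b=1/(r(r+1))$ and $X=(2U)^n$. Take $|I|=n$ and $|J|=l=\lfloor rn/k\rfloor$. Let $m\in\cA_J$, so that $m\leq X^{b/4}$. Suppose that $|f_I^{(m)}|\geq\lambda\geq X^{-b/4}/2$ at $N$ points of a coset of $\Gamma_m$. Lemma \ref{product}(ii) with $q=1$ gives $N\lambda^2\lesssim N^{1/2}+NX^{-3b/4}$, whence $N\lesssim\lambda^{-4}$. Thus, on each coset, the sum of $|f_I^{(m)}|^4$ over the points with $|f_I^{(m)}|\geq X^{-b/4}/2$ is $\lesssim1$.

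If $\alpha$ is not singular, then \eqref{factor} gives
$$|f_I(\alpha)|^{v+4}\leq16|\cA_J|^{-1}\sum_{m\in\cA_J}|f_{I\setminus J}(m^k\alpha)|^v|f_I^{(m)}(\alpha)|^4.$$
The nonsingular points with $|f_I|\geq X^{-b/4}$ therefore contribute $\lesssim U^{-kl}\int|f_{I\setminus J}|^v$ to $\int|f_I|^{v+4}$. The points with $|f_I|<X^{-b/4}$ contribute at most $X^{-b}\int|f_I|^v$. By \eqref{sing}, the singular points contribute $\ll\sum_{J'\neq\emptyset}|\cA_{J'}|^{-v-3}\int|f_{I\setminus J'}|^{v+4}$. Hence, for large $n$,
$$e_{v+4}(n)\leq\max\big(e_v(n-l),\ e_v(n)-bn,\ \max_{n'<n}e_{v+4}(n')\big).$$
The lemma follows by induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5}]
By Proposition \ref{known}, only large $k$ remain. Let $h(g)$ be the maximum of $\min(gr,b)$ over the pairs that are suitable for large $k$. Put
$$a(g)=\begin{cases}h(g)+g(1-h(g)),&1/50<g\leq1,\\2h(g/2),&0<g\leq1/50,\end{cases}$$
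and $\delta(\lambda)=\limsup_{k\to\infty}E(\lambda k)/k$. The two cases of Proposition \ref{reserve} give
$$\delta(\lambda)\leq\max\big(g,\ \delta(\lambda')-\tfrac12(\lambda-\lambda')a(g)\big)\qquad(\lambda\geq\lambda'\geq0,\ \lambda\geq1-g).$$
Let $1=g_0>g_1>\ldots>g_i>0$, and put $\lambda_i=\sum_{j=1}^i2(g_{j-1}-g_j)/a(g_j)$. Since $a\leq1$, we have $\lambda_i\geq1-g_i$. Starting from $\delta(0)=1$, induction gives $\delta(\lambda_i)\leq g_i$. On refining the partition we deduce that
$$\delta(C_0)=0,\qquad\text{where}\quad C_0=\int_0^1\frac{2\,dg}{a(g)}.$$

The range $g>1/50$ is evaluated in the following table. Its last column is rounded up.
$$\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c}
g&h(g)&\int2\,dg/a(g)&\text{value}\\\hline
{[1/10,1]}&2g/(1+2g)&\frac23\log10+\frac65&2.7351\\
{[1/12,1/10]}&1/6&\frac{12}5\log\frac{18}{17}&0.1372\\
{[1/30,1/12]}&3g/(1+6g)&\frac12\log\frac52+\frac72\log\frac{85}{82}&0.5840\\
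{[1/36,1/30]}&1/12&\frac{24}{11}\log\frac{246}{235}&0.0999\\
{[1/50,1/36]}&4g/(1+12g)&\frac25\log\frac{25}{18}+\frac{13}5\log\frac{1175}{1161}&0.1626
\end{array}$$
For $1/((D+1)(D+2))<b\leq1/(D(D+1))$ put $r(b)=(D+1)(1-Db)$. Then $h(g)\geq b$ whenever $g\geq b/r(b)$. So the remaining range contributes
\begin{align*}
2\int_0^{1/100}\frac{dg}{h(g)}&\leq\frac{48}{100}+2\int_0^{1/24}\frac{db}{b\,r(b)}\\
&=\frac{48}{100}+\frac25\log\frac{13}{10}+\sum_{D\geq5}\frac2{D+1}\log\Big(1+\frac2D+\frac2{D^2}\Big)<1.3802.
\end{align*}
Here, for $D\geq8$, we bounded the logarithm by $2/D$. Altogether $C_0<5.099$.

Fix a large integer $j_0$, and put $j_1=\lfloor\log_2((\log k)^2)\rfloor$. For large $k$ we have $E(C_0k)\leq k8^{-j_0}$. Let $j_0\leq j\leq j_1$. While $k8^{-j-1}<E(v)\leq k8^{-j}$, Lemma \ref{tail} with $r=2^j$ lowers $E$ by at least $4^{-j}/8$. Thus $O(k2^{-j})$ applications cross this range. Afterwards, each application with $r=2^{j_1}$ multiplies $E$ by at most $1-r/k$, and $O(k/\log k)$ of them give $E(v)\leq k^{-2}$. These implied constants are absolute. By \eqref{tE},
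$$\grt(k)\leq C_0k+O(k2^{-j_0}+k/\log k)<5.1k.\qedhere$$
\end{proof}

\section{Weighted Weyl sums}\label{s5}
Let $\mathfrak M(H,P)$ be the set of $\alpha$ with $|\alpha-a/q|\leq HP^{-k}$ for some integers $a$ and $1\leq q\leq H$.

\begin{prop}\label{weight}
Let $u>\grt(k)$ and $\eps_0>0$. There are $c>0$ and a function $w:\NN\to[0,\infty)$, with $w(x)\ll x^{\eps_0}$, having the following properties. Let $P$ be a power of two, let $\cI\subset(P,2P]$ be an interval of length $|\cI|$, and put $g_\cI(\alpha)=P^{-1}\sum_{x\in\cI}w(x)e(\alpha x^k)$. Then
\begin{gather}
\sum_{x\in\cI,\ x\equiv a\ (\mathrm{mod}\ q)}w(x)=|\cI|/q+O(P^{1-c})\qquad(q\leq P^c),\label{w1}\\
\int|g_\cI|^u\ll P^{-k}\log2P,\label{w2}\\
g_\cI(\alpha)\ll H^{-2/u}\qquad(1\leq H\leq P^c,\ \alpha\notin\mathfrak M(H,P)).\label{w3}
\end{gather}
\end{prop}
\begin{proof}
We may suppose that $P$ is large, and put $w(x)=0$ for small $x$. Choose $\grt(k)<t<v<u$, and put
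$$\eta=\min\Big(\frac1{10},\frac{(v-t)\varpi}{2k}\Big),\quad\varrho=\frac1{2k}-\frac1u>0,\quad Y=P^{1-\eta},\quad Z=P^\eta.$$
Let $\eps_1>0$ be sufficiently small in terms of these numbers and $\eps_0$.

Take a set $\cA_0\subset[1,Y]$ given by the attainability of $t$, with a much smaller number $\eps_2$ in place of $\eps$. Choose $d_0$ to maximise $d_0^{1-\varrho}\#\{y\in\cA_0:d_0\mid y\}$, and put $\cA=\{y:d_0y\in\cA_0\}$. Then $d_0\leq Y^{\eps_2/\varrho}$ and $|\cA|\geq|\cA_0|/d_0$. Restricting a Weyl sum to multiples of $d_0$ amounts to averaging its translates by $\Gamma_{d_0}$, which does not increase its $L^t$ norm. Thus
\begin{equation}\label{A}
|\cA|\geq Y^{1-\eps_1},\quad\int|f(\alpha;\cA)|^t\leq Y^{\eps_1-k},\quad\#\{y\in\cA:d\mid y\}\leq d^{\varrho-1}|\cA|
\end{equation}
for every $d$, the last by maximality. Define
$$w(x)=|\cA|^{-1}\sum_{y\in\cA,\ y\mid x}y\qquad(P<x\leq2P).$$
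The divisor bound gives $w(x)\ll P^{2\eps_1}$. If $c$ is small, every $y\in\cA$ is coprime to every $q\leq P^c$. Writing $x=yz$ and summing over $z$ then gives \eqref{w1}, with error $O(Y)$.

Let $f^*(\beta)$ be the largest modulus of a part of $f(\beta;\cA)$ in which $y$ is confined to an interval. Convolution with Dirichlet kernels gives $\|f^*\|_t\ll\|f(\cdot\,;\cA)\|_t\log P$. By partial summation in $y$,
\begin{equation}\label{gz}
g_\cI(\alpha)\ll\sum_{Z<z\leq2P}z^{-1}\min\big(f^*(z^k\alpha),\,P/(z|\cA|)\big).
\end{equation}
Hence $\int|g_\cI|^t\ll P^{\eps+\eps_1+k\eta-k}$. Applying Lemma \ref{large} to a constant multiple of $P^{-2\eps_1}g_\cI$, we obtain
\begin{equation}\label{gv}
\int|g_\cI|^v\ll P^{3u\eps_1-k}.
\end{equation}

Put $\lambda=P^{-3u\eps_1/(u-v)}$, so that $\lambda\geq Z^{-1/3}$. Suppose that $|g_\cI(\alpha)|\geq\lambda$. We claim that there are coprime $a,q$ such that
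\begin{equation}\label{inverse}
q\leq Z^{1/4},\qquad g_\cI(\alpha)\ll q^{-2/u}(1+P^k|\alpha-a/q|)^{-1}.
\end{equation}
This gives \eqref{w3} if $c$ is small. It also gives \eqref{w2}, since by \eqref{gv} the set where $|g_\cI|<\lambda$ contributes $O(P^{-k})$.

The terms with $z>Z^2$ contribute $O(Z^{-1/2})$ to \eqref{gz}. Put $\lambda'=\lambda/\log P$. There is then $Z_1\in[Z,Z^2]$ such that $f^*(z^k\alpha)\gg\lambda'$ for $\gg\lambda'Z_1$ integers $z\in(Z_1,2Z_1]$. By partial summation, $f^*$ varies by at most a constant factor on an interval of length $Y^{-k}$. By \eqref{A}, the set where $f^*\gg\lambda'$ is therefore covered by $O(\lambda^{-t}P^{2\eps_1})$ such intervals. Put $\delta=\lambda^{t+1}P^{-3\eps_1}$. We obtain a set $\mathcal Z\subset(Z_1,2Z_1]$ with $|\mathcal Z|\geq\delta Z_1$ and
\begin{equation}\label{close}
\|(z^k-z'^k)\alpha\|\leq Y^{-k}\qquad(z,z'\in\mathcal Z).
\end{equation}

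Since $\eps_1$ is small, $\delta^{-k^2}\leq Z^{1/5}$. Choose distinct $z_0,\ldots,z_k\in\mathcal Z$ in an interval of length $O(1/\delta)$, and put $q=\prod_{i<j}|z_i-z_j|\leq Z^{1/4}$. Lagrange's identity
$$\sum_{i=1}^k\frac{z_i^k-z_0^k}{\prod_{j\neq i}(z_i-z_j)}=1$$
and \eqref{close} give $\|q\alpha\|\leq kqY^{-k}$. So $\alpha=a/q+\beta$ with $|\beta|\leq kY^{-k}$. Next take $z,z'\in\mathcal Z$ with $z^k-z'^k\gg\delta Z_1^k$. We have $|q(z^k-z'^k)\beta|<1/2$, so \eqref{close} shows that $|(z^k-z'^k)\beta|\leq Y^{-k}$. Hence $|\beta|\leq Z^{1/4}P^{-k}$.

Reduce $a/q$ to lowest terms, and sum over $z$ in residue classes modulo $q$. This gives
$$g_\cI(\alpha)=\frac1{|\cA|}\sum_{y\in\cA}\frac{S(q,ay^k)}q\cdot\frac1P\int_\cI e(\beta x^k)\,dx+O(Z^{-1/2}).$$
The error is $o(\lambda)$, and the integral is $O(P/(1+P^k|\beta|))$. By \cite[Theorem 4.2]{Vau} we have $q^{-1}S(q,ay^k)\ll q^{-1/k}(q,y)$. By \eqref{A}, the mean of $(q,y)$ over $\cA$ is at most $\sum_{d\mid q}d^\varrho\ll q^{2\varrho}$. This proves \eqref{inverse}.
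\end{proof}

\section{An asymptotic evaluation}\label{s6}
Let $s\geq4$ and $\iota\in\{1,2\}$, and suppose that $\grt(k)<u<\iota s$. Then $s\geq k+1$. With $w$ as in Proposition \ref{weight}, put
$$r_\theta(n)=\sum_{x_1^k+\ldots+x_s^k=n}\ \prod_{i=1}^skw(x_i)x_i^{k\theta-1},\qquad F(\alpha)=\sum_{x^k\leq2N}kw(x)x^{k\theta-1}e(\alpha x^k).$$
Let $F_P$ denote the latter sum taken instead over a subinterval of $(P,2P]$, with $P$ a power of two. By partial summation, \eqref{w1} and \eqref{w2},
\begin{equation}\label{FP}
F_P\ll P^{k\theta},\qquad\|F_P\|_v\ll P^{k(\theta-1/v)}\log2P\qquad(v\geq u).
\end{equation}

\begin{prop}\label{asym}
There is $\nu>0$ such that, for fixed $\theta$ with $1/s-\nu\leq\theta\leq1/k$, the formula
$$r_\theta(n)=\frac{\Gamma(\theta)^s}{\Gamma(s\theta)}n^{s\theta-1}\big(\grS(n)+O(n^{-\nu})\big)$$
holds for all $n\in[N,2N]$ if $\iota=1$, and for all but $O(N^{1-\nu})$ of them if $\iota=2$.
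\end{prop}
\begin{proof}
We take $\nu\leq1/(2s)$. Let $F^\flat$ be the part of $F$ with $x^k<N/s$. Then
$$r_\theta(n)=\int\big(F(\alpha)^s-F^\flat(\alpha)^s\big)e(-\alpha n)\,d\alpha.$$
Put $c_1=\min(c/(2k),1/(4s))$ and $H=N^{c_1/10}$. Let $\mathfrak m$ be the complement of $\mathfrak M=\mathfrak M(H,N^{1/k})$.

By \eqref{FP}, both $F$ and $F^\flat$ have $L^{\iota s}$ norm $O(N^{\theta-1/(\iota s)+\nu+\eps})$. The sum $F-F^\flat$ involves only $O(1)$ values of $P$, all with $P^k\asymp N$. By \eqref{w2} and \eqref{w3}, its $L^{\iota s}$ norm on $\mathfrak m$ is $O(N^{\theta-1/(\iota s)-c_2})$, with $c_2>0$ independent of $\nu$. For small $\nu$, H\"older's inequality gives
$$\Big(\int_{\mathfrak m}|F^s-(F^\flat)^s|^\iota\Big)^{1/\iota}\ll N^{s\theta-1/\iota-2\nu}.$$
If $\iota=1$, the minor arcs therefore contribute $O(N^{s\theta-1-\nu})$ to $r_\theta(n)$. If $\iota=2$, Bessel's inequality gives the same bound for all but $O(N^{1-2\nu})$ values of $n$.

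Put $V(\beta)=\int_0^{2N}x^{\theta-1}e(\beta x)\,dx$, and define $V^\flat$ with upper limit $N/s$. On $\mathfrak M$ we estimate the terms with $x^k\leq N^{1/2}$ trivially, and use \eqref{w1} for the others. We obtain
$$F(a/q+\beta)=q^{-1}S(q,a)V(\beta)+O(H^2N^{\theta-c_1}),$$
and likewise for $F^\flat$. Since $\mes\mathfrak M\ll H^3/N$, the major arcs contribute
$$\grS(n;H)\int_{|\beta|\leq H/N}\big(V(\beta)^s-V^\flat(\beta)^s\big)e(-\beta n)\,d\beta+O(N^{s\theta-1-c_1/2}),$$
where $\grS(n;H)$ is the part of $\grS(n)$ with $q\leq H$. By \cite[Lemma 4.8]{Vau}, $\grS(n)\ll N^\eps$ and $\grS(n)-\grS(n;H)\ll N^\eps H^{-1/k}$. Moreover
$$V,V^\flat\ll N^\theta(1+N|\beta|)^{-\theta},\qquad V-V^\flat\ll N^\theta(1+N|\beta|)^{-1}.$$
So the integral extends to $\mathbb R$ with error $O(N^{s\theta-1}H^{-\theta})$. By Fourier inversion and Dirichlet's integral, its value is then $\Gamma(\theta)^sn^{s\theta-1}/\Gamma(s\theta)$.
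\end{proof}

\section{The probabilistic method}\label{s7}
From now on $n$ is confined to a set on which $\grS(n)\gg1$. Let $\psi$ be regular of index $\kappa$, with $0\leq\kappa<s/k-1$. Put $\theta=(1+\kappa)/s$, and construct $w$ with $\eps_0=(1-k\theta)/3$. We reset $w(x)=0$ for $x\leq x_0$, where $x_0$ is a large constant. This affects only the implied constants in Sections \ref{s5} and \ref{s6}. Put the numbers $x^k$ into $\grX$ independently, with probabilities
$$\pi_x=\frac{\Gamma(s\theta)^{1/s}}{\Gamma(\theta)}\,kw(x)x^{k\theta-1}\ell(x^k)^{1/s}\ll x^{-\eps_0}.$$
By \eqref{w1}, $\sum_{P<x\leq2P}\pi_x\asymp(P^k\psi(P^k))^{1/s}$ for large $P$. Chernoff's inequality and the Borel--Cantelli lemma show that \eqref{size} holds almost surely.

Call a set of integers \emph{present} if all their $k$-th powers lie in $\grX$. Let $\cH(n)$ be the family of $s$-element sets whose $k$-th powers have sum $n$. Let $Y(n)$ count its present members, and put $\mu(n)=\EE Y(n)$. Define also
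$$T(m)=\sum_{j=1}^{s-1}\ \sum_{\bfa\in\{1,\ldots,s\}^j}\ \sum_{a_1x_1^k+\ldots+a_jx_j^k=m}\pi_{x_1}\cdots\pi_{x_j}.$$

To handle $\ell$ we compare with a smaller exponent, as T\'afula \cite{Taf} does. Take $\upsilon\leq\nu/2$ in \eqref{Xi}. A geometric mean lies between its least and greatest terms. So if all $x_i^k\leq n$, then
$$\Big|\ell(n)^{-1}\prod_{i=1}^s\ell(x_i^k)^{1/s}-1\Big|\leq\Xi(n)\prod_{i=1}^s(n/x_i^k)^\nu.$$
Suppose that $n$ is large and satisfies the formula of Proposition \ref{asym} for both $\theta$ and $\theta-\nu$. It follows that
\begin{equation}\label{mean}
s!\,\mu(n)=\grS(n)\psi(n)\big(1+O(\Xi(n))\big)+O(T(n)),
\end{equation}
with constants independent of $\psi$. The last term accounts for repeated variables.

The next lemma collects known tail bounds. The upper bounds use the disjointness argument of Erd\H os and Tetali \cite{ET}, in a form found in Warnke \cite{War}.

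\begin{lem}\label{prob}
Let $\cH$ be a finite family of nonempty finite sets, with repetitions allowed. Let $Y$ count its present members, and put $\mu=\EE Y$. Let $\cE$ be an event on which each present member meets at most $D$ present members, itself included. Let $\overline\Delta$ be the expected number of ordered pairs of present members that meet, including the diagonal pairs. For $J\in\NN$ and $y>0$,
\begin{gather}
\PP(Y\geq2JD,\ \cE)\leq(\mu/D)^J,\label{p1}\\
\PP(Y\geq\mu+y,\ \cE)\leq\exp\Big(-\frac1D\int_0^y\log(1+z/\mu)\,dz\Big),\label{p2}\\
\PP(Y\leq\mu-y)\leq\exp(-y^2/(2\overline\Delta)).\label{p3}
\end{gather}
\end{lem}
\begin{proof}
The expected number of ordered $J$-tuples of disjoint present members is at most $\mu^J$. On $\cE$ there are at least $\prod_{i=0}^{J-1}(Y-iD)$ such tuples, provided the factors are positive. Markov's inequality gives \eqref{p1}, and with $J=\lceil y/D\rceil$ it gives \eqref{p2}. The bound \eqref{p3} is Janson's inequality \cite{Jan}.
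\end{proof}

We record two consequences. First, if $D\leq K$ and $\overline\Delta\leq K\mu$, then
\begin{equation}\label{conc}
\PP(|Y-\mu|\geq\delta\mu,\ \cE)\leq2\exp(-\delta^2\mu/(4K))\qquad(0<\delta\leq1).
\end{equation}
Secondly, suppose that $D\ll1$, $\mu\ll\grS(n)\psi(n)$ and $\Lambda=\log n/\psi(n)\to\infty$. Take $y=C\grS(n)\log n/\log\Lambda$, with $C$ large. Then $y/\mu\gg\Lambda/\log\Lambda$, so \eqref{p2} gives
\begin{equation}\label{far}
\PP\big(Y\geq2C\grS(n)\log n/\log\Lambda,\ \cE\big)\leq n^{-2}
\end{equation}
for large $n$.

\section{Proofs of Theorems \ref{t1}--\ref{t4}}\label{s8}
It suffices to prove Theorem \ref{t4}. The other three then follow from Theorem \ref{t5}, since $\grS(n)\gg1$ for all $n$ in each range concerned \cite[Theorems 4.5 and 4.6]{Vau}. We may decrease $\upsilon$ when convenient.

\subsection*{The case $s>\grt(k)/2$}
Here $\kappa=0$ and $\iota=2$. By \eqref{FP}, $\|F\|_{2s}^2\ll N^{1/s+\eps}$. Parseval's identity and the bound $w(x)x^{k/s-1}\ll x^{-\eps_0}$ give $\|F\|_2^2\ll N^{1/s-c_3}$ for some $c_3>0$. By H\"older's inequality, for some $c_4>0$,
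$$\int|F|^{2j}\ll N^{j/s-c_4}\qquad(1\leq j<s).$$
Let $\Omega(n)$ be the expected number of ordered pairs of distinct present members of $\cH(n)$ that meet. We have $\sum_{x^k\leq2N}\pi_x\ll N^{1/s+\eps}$. Summing freely over the $s-j$ common elements of such a pair, we find that
$$\sum_{n\leq2N}(\Omega(n)+T(n))\ll N^\eps\sum_{j=1}^{s-1}N^{1-j/s}\int|F|^{2j}+N^{1-1/s+\eps}\ll N^{1-2\upsilon}.$$
Hence all but $O(N^{1-\upsilon})$ integers $n\in[N,2N]$ satisfy both \eqref{mean} and $\Omega(n)+T(n)\leq N^{-\upsilon}$. Call these integers good.

Let $n$ be good. With probability at least $1-N^{-\upsilon}$, the present members of $\cH(n)$ are disjoint and $R_s(n;\grX)=s!\,Y(n)$. Also $\overline\Delta=\mu(n)+\Omega(n)\leq2\mu(n)$. By \eqref{conc},
\begin{equation}\label{one}
\PP\big(|R_s(n;\grX)-s!\,\mu(n)|>\delta s!\,\mu(n)\big)\ll e^{-c_5\delta^2\psi(N)}+N^{-\upsilon},
\end{equation}
with $c_5>0$ independent of $\psi$. If $\psi(x)=o(\log x)$, then \eqref{far} shows that \eqref{upper}, with a suitable constant, fails with probability $O(N^{-\upsilon})$.

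Let $B$ count the good $n\in[N,2N]$ for which the event in \eqref{one} occurs. Adding one element to $\grX$ alters at most $(1+|\grX\cap[1,2N]|)^{s-1}$ of the numbers $R_s(n;\grX)$ with $n\leq2N$. The Efron--Stein inequality \cite{Ste} therefore gives
$$\operatorname{Var}B\leq\sum_{x^k\leq2N}\pi_x\,\EE(1+|\grX\cap[1,2N]|)^{2s-2}\ll N^{2-1/s+\eps}.$$
By Chebyshev's inequality, $B\leq\EE B+N^{1-1/(4s)}$ except with probability $O(N^{-1/(3s)})$. The same holds for the number of good $n$ violating \eqref{upper}.

Now let $N$ and $1/\delta$ run over powers of two, with $1/\delta\leq N$. The failure probabilities have a finite sum, so almost surely these bounds hold for all large $N$. General $N$ and $\delta$ follow by covering and monotonicity, the range $\delta<1/N$ being trivial. In view of \eqref{mean} and \eqref{one}, this gives the conclusions of Theorem \ref{t1}.

\subsection*{The case $s>\grt(k)$}
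Take $\iota=1$ and $\max(\grt(k),s-1)<u<s$. Put
$$5\tau=1/u-1/s,\qquad L(m)=m^{\max(0,\kappa-\tau)}.$$
Split the variables in $T(m)$ into dyadic ranges, at least one of which has $P^k\gg m$. There are at most $s-1<u$ variables, and $\|F_P\|_u\ll P^{k(\kappa/s-5\tau)+\eps}$ by \eqref{FP}. Orthogonality and H\"older's inequality give $T(m)\ll m^{\kappa-4\tau}$. Increasing $x_0$ only decreases $T(m)$, and $T(m)=0$ for $m\leq x_0$. We may thus suppose that
\begin{equation}\label{T}
T(m)\leq m^{\kappa-3\tau}\qquad(m\geq1).
\end{equation}

For $\bfa\in\{1,\ldots,s\}^j$ and $y\in\NN$, let $Z_{\bfa}(m,y)$ count the tuples of distinct $x_i>y$ with $x_i^k\in\grX$ and
$$m\leq a_1x_1^k+\ldots+a_jx_j^k<m+y^\tau.$$
This vanishes unless $m\geq\max(x_0,y)$. Let $\cE_j$ be the event that $Z_{\bfa}(m,y)\leq K_jL(m)$ for all $m,y\in\NN$ and all $\bfa$ of length at most $j$. Here $K_1=1$, $K_j=2Js^2K_{j-1}$ and $J=\lceil4/\tau\rceil$.

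The event $\cE_1$ always holds. Let $1<j<s$. On $\cE_{j-1}$, each tuple counted by $Z_{\bfa}(m,y)$ meets at most $s^2K_{j-1}L(m)$ such tuples. By \eqref{T}, $\EE Z_{\bfa}(m,y)\ll m^{-\tau}L(m)$. Hence \eqref{p1} gives
$$\PP(\cE_{j-1}\setminus\cE_j)\ll\sum_{m\geq x_0}m^{-3}.$$
For large $x_0$, the event $\cE=\cE_{s-1}$ thus has probability at least $1/2$. The constants $K_j$ do not depend on $\psi$.

On $\cE$ we have $R_s(n;\grX)=s!\,Y(n)+O(L(n))$, and Lemma \ref{prob} applies to $\cH(n)$ with $D\ll L(n)$. Also $\overline\Delta\ll\mu(n)L(n)$ by \eqref{T}. For (a), take $\delta$ in \eqref{conc} to be a large constant times $(L(n)\log n/\mu(n))^{1/2}$, and use \eqref{mean} and the Borel--Cantelli lemma. When $\kappa=0$ this $\delta$ is $O((\log n/\psi(n))^{1/2})$, and when $\kappa>0$ it is at most $n^{-\upsilon}$ for large $n$. Part (b) follows in the same way from \eqref{far}.

For (c) we group integers together, following Pliego \cite{Pli}. Fix $0<\delta<1$. For a large integer $X$ put $y=\lfloor X^\tau\rfloor$ and $H=\lceil C_1\log X/\psi(X)\rceil$, with $C_1$ large in terms of $\delta$. For $n\in[X,X+H)$, let $\cH^+(n)$ consist of the members of $\cH(n)$ whose elements all exceed $y$. Define $Y^+(n)$ and $\mu^+(n)$ accordingly. Then
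$$\mu(n)-\mu^+(n)\leq\sum_{x\leq y}T(n-x^k)\ll X^{-2\tau}.$$
By \eqref{p1}, almost surely on $\cE$ we have $Y(n)-Y^+(n)\ll1$ for all large $X$.

Let $\mathcal N\subset[X,X+H)$ contain at least $\delta H$ of the integers under consideration, and form the union of the families $\cH^+(n)$ with $n\in\mathcal N$. Since $H\leq y^\tau$, on $\cE$ each $x$ lies in at most $Z_{(1,\ldots,1)}(X-x^k,y)\ll1$ of its present members. By \eqref{T}, it has $\overline\Delta\ll(1+Hy^{-3\tau})\mu\ll\mu$, where $\mu\gg\delta H\psi(X)$. Apply \eqref{conc} to all these sets $\mathcal N$. For large $X$, the total failure probability is at most
$$2^{H+1}\exp(-c_6\delta^3H\psi(X))\leq X^{-2},$$
with $c_6>0$ independent of $\delta$ and $C_1$.

Almost surely on $\cE$, it follows for all large $X$ that fewer than $\delta H$ integers $n\in[X,X+H)$ have $Y^+(n)\geq(1+\delta)\mu^+(n)$, and fewer than $\delta H$ have $Y^+(n)\leq(1-\delta)\mu^+(n)$. Cover $[X,X+\omega(X)]$ by consecutive intervals of this kind, each of length $o(\omega(X))$. Letting $\delta$ tend to zero through a sequence proves (c). This completes the proof of Theorem \ref{t4}.\qed

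\end{document}
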